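# Curves dominated by modular curves in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraic closure of $\mathbb F_p$. For every $g$ above an explicit bound, of size $p+2\sqrt p+O(1)$, we show that only finitely many curves of genus $g$ over $k$ are dominated by modular curves of level prime to $p$. When $g>64p^{25}$ these curves, and the maps onto them, are defined over $\mathbb F_{p^2}$. Both statements come from theorems on arbitrary curves with many rational points. We also answer a question of Baker, González-Jiménez, González and Poonen: there are only finitely many new modular curves over $\mathbb Q$ of genus at least $2$ whose level is divisible by a given prime.

## Introduction

Let $p$ be a prime and $k$ an algebraic closure of $\mathbb F_p$. A curve $X$ *dominates* a curve $C$ if there is a nonconstant morphism $X\to C$. By the theorem of de Franchis and Severi, a given curve over $k$ or over $\mathbb C$ dominates only finitely many curves of genus at least $2$. Baker, González-Jiménez, González and Poonen [BGGP05, Question 1.12] ask whether, in characteristic zero, this finiteness persists in each genus when $X$ runs through all the modular curves $X_1(N)$. We consider the same problem over $k$, and solve it for levels prime to $p$ in all but finitely many genera. We then use reduction modulo $p$ to settle another of their questions.

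Over $k$ one might expect the opposite behaviour. Bogomolov and Tschinkel [BT02] showed, for $p\ge5$, that the étale covers of any one hyperelliptic curve of genus at least $2$ dominate *every* curve over $k$. Our results show that the congruence covers of the $j$-line are very far from having this property.

We first recall the results of [BGGP05] over $\mathbb Q$. A curve $C/\mathbb Q$ is a *new modular curve of level $N$* if there is a nonconstant $\mathbb Q$-morphism $X_1(N)\to C$ under which the regular differentials of $C$ pull back into the new subspace. Among new modular curves of genus at least $2$, each of the following sets is finite and computable:

i) the curves of given genus [BGGP05, Theorem 1.3];

ii) the curves whose gonality over $\mathbb C$ is at most a given bound [BGGP05, Theorem 1.8];

iii) the curves whose Jacobian is a quotient of $J_0(N)^{\mathrm{new}}$ for some $N$ divisible by $p$ [BGGP05, Theorem 1.10].

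Question 1.11 of that paper asks whether iii) holds with $J_1(N)$ in place of $J_0(N)$. The proof of i) recovers $C$ from finitely many Fourier coefficients, which are algebraic integers of bounded degree and size. No such bounds are available for a morphism which exists only in characteristic $p$.

Now put
$$
g_0(p)=\Bigl(\frac{p+\sqrt{p^3+p^2-p}}{p-1}\Bigr)^2=p+2\sqrt p+O(1).
$$
For $p=2,3,5,7$ the condition $g>g_0(p)$ reads $g\ge 27,20,19,20$ respectively. Our results are as follows.

i) For each $g>g_0(p)$, only finitely many curves of genus $g$ over $k$ are dominated by a curve $X(N)$ with $p\nmid N$ (Theorem 2.2(a)).

ii) Every such curve of genus $g>64p^{25}$ has a model over $\mathbb F_{p^2}$ with at least $(p-1)(g-1)$ rational points. The dominating morphism descends as well (Theorem 2.2(b)).

iii) If Igusa structures of arbitrary $p$-power level are allowed, a dominated curve of genus $g$ and gonality $\gamma$ satisfies $2g-2\le p^3(p^2+1)\gamma^2$. So there are curves over $k$ which no modular curve dominates (Theorem 2.3).

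iv) The set of new modular curves over $\mathbb Q$ of genus at least $2$ and level divisible by $p$ is finite and computable. This answers Question 1.11 affirmatively (Theorem 2.4).

We do not prove i) for $2\le g\le g_0(p)$, nor when the power of $p$ in the level is unbounded.

Section 1 concerns an arbitrary curve $X/\mathbb F_q$ with many rational points. A morphism $X\to C$ over $k$ may be defined only over a very large finite field, so counting rational points in its fibres gives nothing. We use instead the idempotent $P$ which $C$ defines in the endomorphism algebra of the Jacobian of $X$. The rational points of $X$ force the trace of $P$ composed with Frobenius to be very negative (§1.2). This bounds the degree of the correspondence between $C$ and its first Galois conjugate. In §1.3 we pass from one conjugate to all of them, by showing that this trace is unchanged along linearly disjoint composita. In §1.4 we show that near the Drinfeld–Vlăduţ bound the conjugates coincide. Section 2 contains the applications to modular curves.

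Several of our tools have a long history. Supersingular points were used to restrict maps from modular curves by Ogg [Ogg74], and subsequently in [BGGP05] and by Poonen [Poo07]. Forming the compositum of the conjugates of a subfield is an idea of Harris–Silverman and Nguyen–Saito, explained in [Poo07, §2]. The bounds obtained there depend on the degree of the map, whereas ours must be independent of it. Kani [Kan86] studied subfields of a fixed function field by means of the trace form. The sum of powers of Frobenius in §1.4 is that of Drinfeld and Vlăduţ [DV83]. Hallouin and Perret [HP14, HP20] developed the Euclidean form of that argument, including the case of coverings defined over $\mathbb F_q$.

### Notation

Curves are smooth, projective and geometrically connected, and $g_X$ is the genus of $X$. Finiteness statements refer to isomorphism classes. Unless another field is specified, morphisms and gonalities are taken over $k$. Throughout, $q$ is a power of $p$ and $r=\sqrt q$.

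## 1. Quotients of curves with many points

### 1.1. Preliminaries

We recall the theory of correspondences from [Wei48]; see also [Mum70, §21]. For a homomorphism $u$ between Jacobians, let $u^\dagger$ be its adjoint with respect to the canonical polarisations. Let $\operatorname{Tr}$ denote the trace of an endomorphism on the $\ell$-adic Tate module, $\ell\ne p$. A finite morphism $a$ of curves induces mutually adjoint maps $a^*$, $a_*$, with $a_*a^*=\deg a$.

Let $D$, $D'$ be divisors on a product of curves $A\times B$, of degrees $(m,n)$, $(m',n')$ over the two factors. If they induce $u,u'\colon \operatorname{Jac}A\to\operatorname{Jac}B$, then
$$
D\cdot D'=mn'+m'n-\operatorname{Tr}(u'^\dagger u).\tag{1.1.1}
$$

Fix a curve $X/\mathbb F_q$, and let $J$ be its Jacobian over $k$. The form $\langle u,v\rangle=\operatorname{Tr}(uv^\dagger)$ on $\operatorname{End}(J)\otimes\mathbb R$ is positive definite. Let $F\colon X\to X$ be the Frobenius endomorphism of degree $q$, and put $U=F_*/r$. Then $U^\dagger=U^{-1}$.

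Write $K=k(X)=\mathbb F_q(X)\otimes_{\mathbb F_q} k$. Let $\sigma$ be the automorphism of $K$ which is trivial on $\mathbb F_q(X)$ and is the $q$-th power on $k$. Thus $F^*(\sigma f)=f^q$.

By a *subfield* of $K$ we shall always mean a field $L$ with $k\subsetneq L\subset K$ and $K/L$ separable. It corresponds to a separable morphism $\pi_L\colon X\to C_L$. Let $d_L$ be its degree and $g_L$ the genus of $C_L$, and put
$$
P_L=\frac{\pi_L^*\pi_{L*}}{d_L},\qquad t_L=\operatorname{Tr}(P_LU),\qquad \nu_L=\frac{\#X(\mathbb F_q)}{d_L}.
$$
Then $P_L$ is a self-adjoint idempotent, and $\|P_L\|^2=\operatorname{Tr}P_L=2g_L$. Since $t_L=\langle P_LU,P_L\rangle$, we have $|t_L|\le 2g_L$.

The subfield $\sigma L$ has the same index and genus as $L$. If $\sigma L=L$, then by Galois descent $C_L$ and $\pi_L$ are defined over $\mathbb F_q$.

Inseparable morphisms cause no difficulty. If $\pi\colon X\to C$ has inseparable degree $p^s$, then $\pi^*k(C)=L^{p^s}$ for a subfield $L$, and $C$ is a Frobenius twist of $C_L$. As $C_L$ is defined over some finite field, it has only finitely many such twists. They all have the same genus and gonality.

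For two subfields $L$, $L'$ with compositum $M$, let $\alpha\colon C_M\to C_L$ and $\alpha'\colon C_M\to C_{L'}$ be the natural maps. Put $\rho(L,L')=d_Ld_{L'}/d_M$. We have
$$
\pi_{L'*}\pi_L^*=d_M\,\alpha'_*\alpha^*,\qquad
\rho(L,L')\,P_{L'}P_L=\pi_{L'}^*\alpha'_*\alpha^*\pi_{L*}.\tag{1.1.2}
$$

**Lemma 1.1.**

(a) *$P_{\sigma L}=UP_LU^{-1}$. In particular $t_{\sigma L}=t_L$.*

(b) *If $L$ and $L'$ are linearly disjoint over a common subfield $H$, then $P_{L'}P_L=P_H$.*

*Proof.* (a) Since $F^*(\sigma L)=L^q$, we have $\pi_{\sigma L}F=\phi\,\pi_L$ with $\phi$ purely inseparable of degree $q$. Such a morphism satisfies $\phi^*\phi_*=q$. Therefore $F^*P_{\sigma L}F_*=qP_L$.

(b) Let $\beta\colon C_L\to C_H$ and $\beta'\colon C_{L'}\to C_H$ be the natural maps. By hypothesis $C_M$ is the normalisation of their fibre product. Hence $\alpha'_*\alpha^*=\beta'^*\beta_*$ and $\rho(L,L')=d_H$. Now apply (1.1.2). ∎

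For $\lambda>0$, we say that $X$ is *$\lambda$-rich* if $\#X(\mathbb F_q)\ge\lambda(g_X-1)$. In that case the Riemann–Hurwitz formula gives, for every subfield $L$,
$$
\nu_L\ge\lambda(g_L-1).\tag{1.1.3}
$$

### 1.2. Two intersection inequalities

The first inequality uses the rational points of $X$. It makes no assumption on the fields of definition of $L$ and $L'$.

**Proposition 1.2.** *For any subfields $L$, $L'$ and any $n\ge1$,*
$$
\operatorname{Tr}(P_{L'}P_LU^n)\le r^n+r^{-n}-r^{-n}\,\frac{\#X(\mathbb F_q)}{\rho(L,L')}.
$$

*Proof.* Let $M=LL'$. On $X\times C_M$ consider the effective divisors
$$
D\colon\ \pi_L(F^nx)=\alpha(y),\qquad D'\colon\ \pi_{L'}(x)=\alpha'(y),
$$
each defined as the pullback of a diagonal. Their degrees over the two factors are $(d_L/d_M,\ q^nd_L)$ and $(d_{L'}/d_M,\ d_{L'})$. They induce the homomorphisms $\alpha^*\pi_{L*}F_*^n$ and $\alpha'^*\pi_{L'*}$. By (1.1.1) and (1.1.2),
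$$
D\cdot D'=\rho(L,L')\bigl(q^n+1-r^n\operatorname{Tr}(P_{L'}P_LU^n)\bigr).
$$

These divisors have no common component. Indeed, $D'\to C_M$ is a base change of the separable morphism $\pi_{L'}$. So on the normalisation of any component of $D'$, the map $(x,y)\mapsto\alpha(y)$ is nonconstant and separable. The map $(x,y)\mapsto\pi_L(F^nx)$ has zero differential, and therefore differs from it.

Both divisors contain the point $(x,\pi_M(x))$ for each $x\in X(\mathbb F_q)$. Hence $D\cdot D'\ge\#X(\mathbb F_q)$, which is the assertion. ∎

**Corollary 1.3.** *Every subfield satisfies*
$$
\nu_L\le q+1-r\,t_L\le q+1+2rg_L.
$$
*In particular $\#X(\mathbb F_q)\le(q+1)\deg f$ for every nonconstant $f\in K$.*

*Proof.* Take $L'=L$ and $n=1$. For the last statement, extract $p$-th roots until $f$ is separating, and take $L=k(f)$. ∎

The second inequality says that $P_L$ and $P_{\sigma L}$ are nearly orthogonal unless the compositum of $L$ and $\sigma L$ is small.

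**Proposition 1.4.** *Let $g_L\ge2$ and $e=[L\cdot\sigma L:L]$. Then*
$$
\frac{t_L^2}{2g_L}\le\operatorname{Tr}(P_LP_{\sigma L})\le2+\frac{2g_L-2}{e}.
$$

*Proof.* Write $P=P_L$ and $g=g_L$. We have $t_L=\langle PUP,P\rangle$, and $\|PUP\|^2=\operatorname{Tr}(PP_{\sigma L})$ by Lemma 1.1(a). The first inequality is therefore the Cauchy–Schwarz inequality.

Put $M=L\cdot\sigma L$, and let $W$ be the image of $C_M$ in $C_L\times C_{\sigma L}$. It is birational to $C_M$, has degree $e$ over each factor, and induces $u=\alpha'_*\alpha^*$. The first formula in (1.1.2) gives $\operatorname{Tr}(u^\dagger u)=e^2\operatorname{Tr}(PP_{\sigma L})$. So
$$
W^2=e^2\bigl(2-\operatorname{Tr}(PP_{\sigma L})\bigr).
$$
On the other hand, adjunction and Riemann–Hurwitz give
$$
W^2+2e(2g-2)=2p_a(W)-2\ge2g_M-2\ge e(2g-2).
$$
Thus $W^2\ge-e(2g-2)$, and the second inequality follows. ∎

### 1.3. Finiteness

For a subfield $L$, define
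$$
L_0=L,\qquad L_m=L_{m-1}\cdot\sigma L_{m-1},\qquad e_m=[L_m:L_{m-1}]\quad(m\ge1).
$$
As $[K:L]$ is finite, the chain stabilises. Its union $\widetilde L$ is the smallest $\sigma$-stable subfield containing $L$. The results of §1.2 will bound $e_1$. The next lemma is what allows us to bound the length of the chain.

**Lemma 1.5.** *For $m\ge1$ we have $e_{m+1}\le e_m$. If equality holds, then $t_{L_m}=t_{L_{m-1}}$.*

*Proof.* Both $L_m$ and $\sigma L_m$ are extensions of $\sigma L_{m-1}$ of degree $e_m$, and their compositum is $L_{m+1}$. So $e_{m+1}\le e_m$, with equality exactly when they are linearly disjoint over $\sigma L_{m-1}$. In that case Lemma 1.1 gives
$$
t_{L_m}=\operatorname{Tr}(P_{L_m}UP_{L_m})=\operatorname{Tr}(P_{L_m}P_{\sigma L_m}U)=\operatorname{Tr}(P_{\sigma L_{m-1}}U)=t_{L_{m-1}}.\qquad∎
$$

*Remark.* This calculation is modelled on the one by which Casselman [Cas77] relates characters of $p$-adic groups to Jacquet modules.

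**Theorem 1.6.** *Let $\lambda>0$ and $g\ge2$ satisfy*
$$
\lambda(g-1)>q+1+2\sqrt{qg}.\tag{1.3.1}
$$

(a) *There is an explicit constant $B=B(q,\lambda,g)$ such that $[\widetilde L:L]\le B$ for every $\lambda$-rich curve $X/\mathbb F_q$ and every subfield $L\subset k(X)$ of genus $g$.*

(b) *Only finitely many curves of genus $g$ over $k$ are dominated by $\lambda$-rich curves over $\mathbb F_q$.*

*Proof.* (a) Put $\tau=(\lambda(g-1)-q-1)/r$, so that $\tau>2\sqrt g$. By (1.1.3) and Corollary 1.3 we have $t_L\le-\tau$. Proposition 1.4 then gives $\tau^2\le4g+4g(g-1)/e_1$. Hence
$$
e_1\le b:=\max\Bigl(1,\ \frac{4g(g-1)}{\tau^2-4g}\Bigr).
$$

Abbreviate $\nu_{L_m}$, $g_{L_m}$, $t_{L_m}$ to $\nu_m$, $g_m$, $t_m$. Suppose that $e_i=e_{i+1}=\dots=e_j=\varepsilon\ge2$, with $1\le i\le j$. By Lemma 1.5, $t_{j-1}=t_{i-1}$. Apply Corollary 1.3 to $L_{j-1}$ and (1.1.3) to $L_{i-1}$:
$$
\varepsilon^{\,j-i}\nu_{i-1}=\nu_{j-1}\le q+1-r\,t_{i-1}\le q+1+2rg_{i-1}\le(r+1)^2+\frac{2r}{\lambda}\,\nu_{i-1}.
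$$
By (1.3.1) we have $\nu_{i-1}\ge\nu_0\ge\lambda(g-1)>(r+1)^2$. It follows that $\varepsilon^{\,j-i}\le1+2r/\lambda$, and so
$$
e_ie_{i+1}\cdots e_j\le b\,(1+2r/\lambda).
$$
The sequence $(e_m)$ is nonincreasing and takes fewer than $b$ values other than $1$. Therefore
$$
[\widetilde L:L]=\prod_me_m\le B:=\bigl(b\,(1+2r/\lambda)\bigr)^b.
$$

(b) By the discussion of inseparable morphisms in §1.1, it suffices to consider the curves $C_L$. From (1.1.3), part (a) and Corollary 1.3,
$$
\lambda(g_{\widetilde L}-1)\le\nu_{\widetilde L}\le B\nu_L\le B\,(q+1+2rg).
$$
So $C_{\widetilde L}$ has bounded genus. It is defined over $\mathbb F_q$, and therefore belongs to a finite set of curves independent of $X$ and $L$.

Finally, the de Franchis–Severi theorem, which holds in all characteristics [Sam66, Kan86], says that a function field of one variable over $k$ has only finitely many subfields of genus at least $2$ over which it is separable. Apply it to each of the finitely many fields $\widetilde L$. ∎

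**Example 1.7.** Let $Y/\mathbb F_q$ have genus at least $2$, and let $y\in Y(\mathbb F_q)$. Every geometrically connected étale cover of $Y$ in which $y$ splits completely is $\lambda$-rich, with $\lambda=1/(g_Y-1)$. These covers therefore dominate only finitely many curves of each sufficiently large genus. So the theorem of Bogomolov and Tschinkel fails as soon as one rational point is required to split.

### 1.4. Descent

The Drinfeld–Vlăduţ bound [DV83] states that $\limsup\#X(\mathbb F_q)/g_X\le r-1$ as $g_X\to\infty$. Close to this bound, $\widetilde L$ is $L$ itself when the genus is large. Note that $6r/(7r-1)<1$.

**Theorem 1.8.** *Suppose that $\lambda>\dfrac{6r}{7r-1}\,(r-1)$.*

(a) *There is a constant $g_1=g_1(q,\lambda)$ such that, for every $\lambda$-rich curve $X/\mathbb F_q$, every subfield $L\subset k(X)$ of genus at least $g_1$ satisfies $\sigma L=L$.*

(b) *If $r\ge2$ and $\lambda=r-1$, one may take $g_1=64r^{25}+1$.*

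*Proof.* Decreasing $\lambda$ if necessary, we may assume that $\lambda\le r-1$. Suppose that $h=g_L-1\ge1$ and $e=[L\cdot\sigma L:L]\ge2$. We have to bound $h$. Put
$$
P=P_L,\qquad P'=P_{\sigma L},\qquad Q=P+P',\qquad c_n=\operatorname{Tr}(Q^2U^n).
$$
Taking adjoints shows that $c_{-n}=c_n$. So for every $m\ge2$,
$$
0\le\bigl\|Q(1+U+\dots+U^{m-1})\bigr\|^2=mc_0+2\sum_{n=1}^{m-1}(m-n)c_n.\tag{1.4.1}
$$

We estimate $c_n$ from $Q^2=P+P'+PP'+P'P$. Proposition 1.4 gives
$$
c_0\le8+4(1+e^{-1})h.
$$
Next, $\rho(L,L)=\rho(\sigma L,\sigma L)=d_L$ and $\rho(L,\sigma L)=ed_L$. So Proposition 1.2 and (1.1.3) give
$$
c_n\le4(r^n+r^{-n})-2(1+e^{-1})\lambda h\,r^{-n}\qquad(n\ge1).
$$
For $n=1$ there is a better estimate. By Lemma 1.1(a), $\operatorname{Tr}(PP'U)=\operatorname{Tr}(PUP)=\operatorname{Tr}(PU)$, so this term can be bounded without the factor $e^{-1}$. We obtain
$$
c_1\le4(r+r^{-1})-2(1+e^{-1})\lambda h\,r^{-1}-(1-e^{-1})\lambda h\,r^{-1}.
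$$

Let $s=\sum_{i=0}^{m-1}r^{-i}$, so that $s<r/(r-1)$. We have the identities
$$
m+\sum_{n=1}^{m-1}(m-n)(r^n+r^{-n})=r^{m-1}s^2,\qquad\sum_{n=1}^{m-1}(m-n)r^{-n}=\frac{m-s}{r-1}.
$$
Put $\delta=m-\lambda(m-s)/(r-1)$, which is positive. Substituting our estimates into (1.4.1) gives
$$
0\le8r^{m-1}s^2+4(1+e^{-1})h\delta-2(m-1)(1-e^{-1})\lambda h/r.
$$
As $e\ge2$, this implies
$$
h\Bigl(\frac{(m-1)\lambda}{r}-6\delta\Bigr)\le8r^{m-1}s^2.\tag{1.4.2}
$$

(a) As $m\to\infty$, the coefficient of $h$ in (1.4.2) is
$$
m\Bigl(\frac{\lambda(7r-1)}{r(r-1)}-6\Bigr)+O(1).
$$
By hypothesis it is positive for some $m$ depending only on $q$ and $\lambda$. This bounds $h$.

(b) Here $\delta=s<2$ and $\lambda/r\ge\frac12$. For $m=26$ the coefficient of $h$ exceeds $\frac12$, and so $h<64r^{25}$. ∎

*Remark.* Let $(X_i)$ be a sequence of curves over $\mathbb F_q$ with $g_{X_i}\to\infty$ and $\#X_i(\mathbb F_q)/g_{X_i}\to r-1$. For any $\lambda<r-1$, all but finitely many $X_i$ are $\lambda$-rich. So both theorems apply to quotients of large genus of the $X_i$. Examples include the Shimura curves of Ihara [Iha81] and the tower of Garcia and Stichtenoth [GS95].

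## 2. Quotients of modular curves

### 2.1. Supersingular points

For $N\ge3$ prime to $p$, let $X(N)$ be the complete curve over $k$ classifying elliptic curves with a basis of the $N$-torsion having a fixed Weil pairing. Every modular curve of level prime to $p$ is dominated by one of these.

Let $\mu$ be the degree of $j$ on $X(N)$, let $c$ be the number of cusps, and let $S$ be the number of supersingular points. The genus formula and the Eichler–Deuring mass formula [KM85, §12.4] give
$$
2g_{X(N)}-2+c=\frac\mu6,\qquad S=\frac{(p-1)\mu}{12}.\tag{2.1.1}
$$

We use the following standard model of $X(N)$ over $\mathbb F_{p^2}$; see [Poo07, §3]. Let $\Lambda$ be the étale group scheme $(\mathbb Z/N)^2$ on which the $p^2$-Frobenius acts as $-p$. Fix an isomorphism $\bigwedge^2\Lambda\simeq\mu_N$, and take the compactified moduli space of elliptic curves $E$ with a symplectic isomorphism $E[N]\simeq\Lambda$. Every supersingular elliptic curve has a model over $\mathbb F_{p^2}$ with Frobenius $-p$ [BGGP05, Lemma 3.21]. Hence all the supersingular points of this model are rational.

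**Proposition 2.1.**

(a) *The curve $X(N)/\mathbb F_{p^2}$ is $(p-1)$-rich.*

(b) *Every nonconstant $f\in k(X(N))$ satisfies*
$$
\frac{\deg f}{\deg j}\ge\frac{p-1}{12(p^2+1)}.
$$

*Proof.* Part (a) follows from (2.1.1). Part (b) follows from (2.1.1) and Corollary 1.3. ∎

### 2.2. Level prime to $p$

**Theorem 2.2.**

(a) *For each $g>g_0(p)$, only finitely many curves of genus $g$ over $k$ are dominated by a curve $X(N)$ with $p\nmid N$.*

(b) *Let $p\nmid N$, and let $\pi\colon X(N)\to C$ be a nonconstant morphism over $k$, with $g_C>64p^{25}$. Then $C$ has a model $C_0/\mathbb F_{p^2}$ such that $\pi$ is defined over $\mathbb F_{p^2}$ on the model of §2.1. Moreover*
$$
\#C_0(\mathbb F_{p^2})\ge(p-1)(g_C-1).
$$

*Proof.* (a) Apply Theorem 1.6 with $q=p^2$ and $\lambda=p-1$. Condition (1.3.1) becomes $(p-1)g-2p\sqrt g-p(p+1)>0$, which is equivalent to $g>g_0(p)$.

(b) Write $\pi^*k(C)=L^{p^s}$ as in §1.1. By Theorem 1.8(b), $L$ is $\sigma$-stable, and hence so is $L^{p^s}$. This gives the model $C_0$ and the descent of $\pi$.

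The morphism $\pi$ takes rational points to rational points, and each of its fibres has at most $d_L$ points. So $\#C_0(\mathbb F_{p^2})\ge\nu_L$, and we conclude by (1.1.3). ∎

*Remark.* For $p\ge29$ one can take $m=8$ in (1.4.2), and replace $64p^{25}$ by $16p^7$.

### 2.3. Igusa curves

Keep $N\ge3$ prime to $p$. For $e\ge1$, let $X_e$ be the curve obtained from $X(N)$ by adding an Igusa structure of level $p^e$. Let $K_e=k(X_e)$, and let $c_e$ be the number of cusps of $X_e$.

We need the following facts from [KM85, §§12.6–12.9]. The cover $X_e\to X(N)$ is Galois with group $(\mathbb Z/p^e)^\times$. It is totally ramified at the supersingular points and étale elsewhere. Furthermore
$$
\chi_e:=2g_{X_e}-2+c_e=p^{2e-1}S.\tag{2.3.1}
$$
Igusa structures are defined over $\mathbb F_p$, so the cover descends to our model over $\mathbb F_{p^2}$. By total ramification, its $S$ supersingular points are rational.

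Thus $X_e$ is $2p^{1-2e}$-rich, and Theorem 1.6 applies when $e$ is bounded. For unbounded $e$ we use wild ramification in place of rational points.

**Theorem 2.3.** *Let $C/k$ have genus $g$ and gonality $\gamma$. If $C$ is dominated by $X_e$ for some $N$ and $e$, then*
$$
2g-2\le p^3(p^2+1)\gamma^2.
$$
*In particular, no hyperelliptic curve of genus greater than $2p^3(p^2+1)+1$ is so dominated.*

*Proof.* Put $A=p^3(p^2+1)$. We may assume that $e\ge2$ and, by §1.1, that $C=C_L$ for a subfield $L$ of $K_e$. Choose $f\in L$ with $[L:k(f)]=\gamma$. Let $m\ge2$ be least such that $f\in K_m$, and put $\Delta=[K_m:k(f)]$. We claim that
$$
\Delta\ge\chi_m/A.\tag{2.3.2}
$$
For $m=2$ this follows from Corollary 1.3 and (2.3.1).

Let $m>2$, and let $\theta$ generate $\operatorname{Gal}(K_m/K_{m-1})$, a group of order $p$. For a supersingular point $x\in X_m$ with local parameter $z$, put $i_x=\operatorname{ord}_x(\theta z-z)$. The formulae of Hurwitz and Hilbert give
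$$
\chi_m=p\chi_{m-1}+(p-1)\sum_xi_x,
$$
whence $\sum_xi_x=\chi_m/p$.

After a fractional linear transformation, we may assume that $f$ is regular at every supersingular point. The function $\theta f-f$ is nonzero by the choice of $m$. It has degree at most $2\Delta$, and vanishes to order at least $i_x$ at $x$. So $2\Delta\ge\chi_m/p$, which proves (2.3.2).

The extension $K_e/K_2$ is cyclic of $p$-power degree. Hence $LK_m=K_n$ for some $n\ge m$, and
$$
p^{n-m}=[LK_m:K_m]\le[L:k(f)]=\gamma.
$$
Let $d=[K_n:L]$, so that $d\gamma=p^{n-m}\Delta$. By Riemann–Hurwitz, (2.3.1) and (2.3.2),
$$
2g-2\le\frac{\chi_n}{d}=\frac{p^{2(n-m)}\chi_m\,\gamma}{p^{n-m}\Delta}\le A\,p^{n-m}\gamma\le A\gamma^2.\qquad∎
$$

*Remark.* The exponent $2$ cannot be lowered. For fixed $N$, the curve $X_e$ itself has gonality $O(p^e)$ and genus of order $p^{2e}$.

### 2.4. New modular curves over $\mathbb Q$

In this section $X_1(N)$ is the model over $\mathbb Q$ used in [BGGP05], on which the cusp $\infty$ is rational, and gonalities are taken over $\mathbb C$.

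A quotient of $J_1(N)^{\mathrm{new}}$ of dimension $g$ has conductor $N^g$, by Carayol's theorem [BGGP05, §1]. So a new modular curve of positive genus whose Jacobian is such a quotient has level $N$. The following therefore answers [BGGP05, Question 1.11].

**Theorem 2.4.** *A new modular curve over $\mathbb Q$ of genus at least $2$ and level divisible by $p$ has gonality at most $p^3+p^2+2p$. The set of all such curves is finite and computable.*

*Proof.* The second statement follows from the first by [BGGP05, Theorem 1.8], recalled in the introduction.

Let $\pi\colon X_1(N)\to C$ exhibit $C$ as a new modular curve, with $p\mid N$. Up to isogeny, $J_1(N)^{\mathrm{new}}$ is a product of pairwise nonisogenous $\mathbb Q$-simple factors, one for each Galois orbit of newforms [BGGP05, §3.1]. So $\pi^*H^0(C_{\mathbb C},\Omega^1)$ is spanned by newforms, and is stable under the diamond operators. As $g_C\ge2$, an automorphism of $X_1(N)$ preserving this space descends uniquely to $C$ [BGGP05, §2.2]. Put
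$$
G=\ker\bigl((\mathbb Z/N)^\times\to(\mathbb Z/(N/p))^\times\bigr),\qquad W=X_1(N)/G,\qquad Y=C/G.
$$
We obtain a morphism $W\to Y$ over $\mathbb Q$. The gonality of $C$ is at most $\#G$ times that of $Y$, and $\#G\le p$. We may therefore assume that $g_Y\ge2$.

The differentials of $Y$ pull back to a space spanned by newforms of level $N$ whose characters are defined modulo $N/p$. As in the treatment of $J_0(N)$ in [BGGP05], we distinguish two cases.

*Suppose that $p^2\mid N$.* Each of these newforms has $a_p=0$ [Miy89, Theorem 4.6.17], and hence $a_n=0$ whenever $p\mid n$. Let $y\in Y$ be the image of $\infty$. A regular differential vanishing to order exactly $p-1$ at $y$ would pull back to a cusp form whose first nonzero Fourier coefficient has index divisible by $p$. So no such differential exists.

By Riemann–Roch, there is then a function on $Y$ with polar divisor $p\,(y)$. Thus $C$ has gonality at most $p^2$.

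*Suppose that $N=pM$ with $p\nmid M$.* Now $\#G=p-1$, and $W$ is the modular curve for $\Gamma_1(M)\cap\Gamma_0(p)$. We work over the strict henselisation $R$ of $\mathbb Z_{(p)}$. By [DR73], $W$ has a normal semistable model whose special fibre consists of two copies of $X_1(M)_k$, crossing at the supersingular points.

The abelian part of the reduction of $\operatorname{Jac}W$ therefore has dimension $2g_{X_1(M)}$. All of it is accounted for by the $p$-old subvariety, which is isogenous to $J_1(M)^2$ and has good reduction. Since $\operatorname{Jac}Y$ is isogenous to a factor of the complementary $p$-new part, it has purely toric reduction.

Let $d$ be the degree of $W\to Y$. One of the two components defines a valuation on the function field of $W$ over $\operatorname{Frac}R$. Restrict it to the function field of $Y$, and let $\kappa$ be the residue field of the restriction. Then
$$
[k(X_1(M)):\kappa]\le d.
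$$
In particular $\kappa$ is transcendental over $k$. By Zariski's theorem [Liu02, Theorem 8.3.26], it is the function field of a component of the special fibre $\mathcal Y_s$ of some proper regular model of $Y$ over $R$.

As $Y$ has a rational point, $\mathcal Y_s$ has a component of multiplicity one. Raynaud's theorem [Ray70], [BLR90, 9.5/4] then identifies $\operatorname{Pic}^0_{\mathcal Y_s/k}$ with the identity component of the special fibre of the Néron model of $\operatorname{Jac}Y$. This group is a torus, and it surjects onto the Jacobian of the normalisation of each component. Hence $\kappa$ has genus zero, and $X_1(M)_k$ carries a nonconstant function of degree at most $d$.

Let $\mu_1$ be the degree of $j$ on $X_1(M)$. The ratio in Proposition 2.1(b) is unchanged by pullback, so that proposition gives
$$
d\ge\frac{(p-1)\mu_1}{12(p^2+1)}.
$$
The genus formula gives $g_W-1\le(p+1)\mu_1/12$. Therefore
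$$
g_Y-1\le\frac{g_W-1}{d}\le\frac{(p+1)(p^2+1)}{p-1}.
$$
A complex curve of genus $g_Y\ge2$ has gonality at most $g_Y$. So the gonality of $C$ is at most $(p-1)g_Y\le p^3+p^2+2p$. ∎

## References

Statement and section numbers in [BGGP05] and [Poo07] refer to the arXiv versions.

[BGGP05] M. Baker, E. González-Jiménez, J. González and B. Poonen, *Finiteness results for modular curves of genus at least 2*, Amer. J. Math. 127 (2005); arXiv:math/0211394.

[BLR90] S. Bosch, W. Lütkebohmert and M. Raynaud, *Néron models*, Springer, 1990.

[BT02] F. Bogomolov and Yu. Tschinkel, *Unramified correspondences*, Contemp. Math. 300 (2002); arXiv:math/0202223.

[Cas77] W. Casselman, *Characters and Jacquet modules*, Math. Ann. 230 (1977).

[DR73] P. Deligne and M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349, Springer, 1973.

[DV83] V. G. Drinfeld and S. G. Vlăduţ, *Number of points of an algebraic curve*, Funct. Anal. Appl. 17 (1983).

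[GS95] A. Garcia and H. Stichtenoth, *A tower of Artin–Schreier extensions of function fields attaining the Drinfeld–Vladut bound*, Invent. Math. 121 (1995).

[HP14] E. Hallouin and M. Perret, *From Hodge index theorem to the number of points of curves over finite fields*, arXiv:1409.2357.

[HP20] E. Hallouin and M. Perret, *Number of points of curves over finite fields in some relative situations from an euclidean point of vue*, arXiv:2005.12190.

[Iha81] Y. Ihara, *Some remarks on the number of rational points of algebraic curves over finite fields*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[Kan86] E. Kani, *Bounds on the number of non-rational subfields of a function field*, Invent. Math. 85 (1986).

[KM85] N. Katz and B. Mazur, *Arithmetic moduli of elliptic curves*, Princeton University Press, 1985.

[Liu02] Q. Liu, *Algebraic geometry and arithmetic curves*, Oxford University Press, 2002.

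[Miy89] T. Miyake, *Modular forms*, Springer, 1989.

[Mum70] D. Mumford, *Abelian varieties*, Oxford University Press, 1970.

[Ogg74] A. Ogg, *Hyperelliptic modular curves*, Bull. Soc. Math. France 102 (1974).

[Poo07] B. Poonen, *Gonality of modular curves in characteristic $p$*, Math. Res. Lett. 14 (2007); arXiv:math/0601141.

[Ray70] M. Raynaud, *Spécialisation du foncteur de Picard*, Publ. Math. IHÉS 38 (1970).

[Sam66] P. Samuel, *Lectures on old and new results on algebraic curves*, Tata Institute, 1966.

[Wei48] A. Weil, *Sur les courbes algébriques et les variétés qui s'en déduisent*, and *Variétés abéliennes et courbes algébriques*, Hermann, 1948.
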